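\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{parskip}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{qst}[thm]{Question}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\nc}[1]{\langle\langle#1\rangle\rangle}

\begin{document}

\title{One-relator surface groups with torsion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the quotient of a closed orientable hyperbolic surface group by a proper power is hyperbolic and virtually special, hence residually finite. When the exponent is at least $4$, we show that every isomorphism between two such quotients is induced by a homeomorphism of the surfaces.
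\end{abstract}

\section{Introduction}

Two conjectures have guided much of the work on one-relator groups with torsion. Newman's spelling theorem \cite{New} implies that these groups are hyperbolic, and Baumslag conjectured that they are residually finite \cite{Bau}. Wise confirmed this by showing that they are \emph{virtually compact special}, i.e., virtually fundamental groups of compact special cube complexes \cite{Wise}. The second conjecture is due to Magnus \cite{MKS}. It predicts that two elements of a free group define isomorphic one-relator groups only when an automorphism carries one to the other or to its inverse. This is false in general \cite{MP}, but Pride proved it for two-generator groups with torsion \cite{Pri}.

Hempel \cite{Hem} began the study of \emph{one-relator surface groups}, in which the free group is replaced by the fundamental group of a closed surface. These are two-relator groups, so the classical theory does not apply directly. Parts of it have been carried over by Hempel, Howie \cite{How}, Bogopolski \cite{Bog}, Howie--Saeed \cite{HS}, Dicks--Linnell \cite{DL}, and Antol\'in--Dicks--Linnell \cite{ADL}. To our knowledge, neither Baumslag's conjecture nor Magnus's conjecture has been settled for one-relator surface groups with torsion. In this article we prove the first for all exponents and the second for all exponents at least $4$.

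Throughout, $S$ and $S'$ are closed, connected, orientable surfaces of genus at least two. We call a nontrivial element of a group \emph{indivisible} if it is not a proper power. For an indivisible $w\in\pi_1(S)$ we write
\[G(S,w,n)=\pi_1(S)/\nc{w^n}.\]
The curve $w$ is not assumed to be simple.

\begin{thm}\label{special}
If $n\geq 2$, then $G(S,w,n)$ is hyperbolic and virtually compact special.
\end{thm}

When $n$ is sufficiently large, depending on $w$, this follows from group-theoretic Dehn filling \cite{Osin,GM} and the malnormal special quotient theorem \cite{Wise,AGM}. Combining Theorem \ref{special} with \cite{HW} and \cite{MZ} gives the following.

\begin{cor}
If $n\geq2$, then $G(S,w,n)$ is residually finite, linear over $\ZZ$, and conjugacy separable.
\end{cor}

Our second theorem says that the group remembers both the surface and the curve.

\begin{thm}\label{rigid}
Let $m\geq2$ and $n\geq4$. Every isomorphism $G(S,w,m)\to G(S',v,n)$ is induced, up to conjugation, by a homeomorphism $S\to S'$ which takes $w$ to a curve freely homotopic to $v^{\pm1}$. If such an isomorphism exists, then $m=n$.
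\end{thm}

So for $n\geq 4$ these groups are classified by the genus, the exponent, and the mapping class group orbit of the unoriented curve. The last of these can be recognized by the algorithm of Levitt and Vogtmann \cite{LV}.

The closest earlier results that we know concern large exponents. Dahmani and Guirardel \cite{DG} recognize certain relatively hyperbolic groups from infinite families of their Dehn fillings. Coulon, Sisto, and Wilton \cite{CSW} prove a Dehn--Nielsen--Baer theorem for the quotient of $\pi_1(S)$ by the $n$th powers of all simple closed curves, for suitable large $n$. In Theorem \ref{rigid} a single filling suffices, and the bound on $n$ depends neither on the curve nor on the genus. We deduce it from a more general statement about homomorphisms.

\begin{thm}\label{lift}
Suppose that $S$ and $S'$ have the same genus, that $n\geq4$, and that $p$ is a prime dividing $n$. Let $\rho:\pi_1(S)\to G(S',v,n)$ be a homomorphism which is surjective on first homology with $\FF_p$ coefficients. Then $\rho$ lifts to an isomorphism $\pi_1(S)\to\pi_1(S')$.
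\end{thm}

\begin{cor}\label{out}
Let $n\geq4$. The stabilizer of the unoriented curve $w$ in the extended mapping class group of $S$ maps onto $\operatorname{Out}(G(S,w,n))$. If $w$ fills $S$, this map is an isomorphism of finite groups.
\end{cor}

Theorem \ref{rigid} is false when $m=n=2$ (Remark \ref{two}). For $n=3$ we can prove it only when the genus is at least three and $v$ is not null-homologous (Remark \ref{three}). We leave the following open.

\begin{qst}
Does Theorem \ref{rigid} hold for every curve when $n=3$? When $n=2$, does the group still determine the mapping class group orbit of the curve?
\end{qst}

\subsection{Methods}

Both proofs use the stackings of Louder and Wilton \cite{LW1}. A stacking orders the positions of a word so that it has a highest and a lowest occurrence of each of its letters. A disk labeled by an $n$th power passes through these positions $n$ times, and this costs more Euler characteristic than the disk supplies. Counts of this kind go back to Duncan and Howie \cite{DH}; see also \cite{CL,GMW}.

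For Theorem \ref{special}, we follow Hempel and Howie in passing to an infinite cyclic cover of $S$. This writes our group as an HNN extension of a one-relator group with torsion. The count shows that the splitting is acylindrical, and Wise's hierarchy theorem then applies.

For Theorem \ref{lift}, we represent $\rho$ by a map to $S'$ from $S$ with some disks removed. An area estimate finds a point of $S'$ with few preimages. After deleting this point we have a map to a graph, with a few additional boundary components. We adapt the proof of Louder and Wilton's dependence theorem \cite{LW2} to allow for these components, and conclude that no disks needed to be removed.

\subsection{Outline}

Section \ref{sect:def} introduces stackings and pictures. In Section \ref{sect:conj} we show that conjugacies between Magnus subgroups lift to the free group, and in Section \ref{sect:special} we prove Theorem \ref{special}. Section \ref{sect:count} contains the main inequality and is independent of the two sections before it. Theorems \ref{rigid} and \ref{lift} and Corollary \ref{out} are proved in Section \ref{sect:lift}.

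\section{Preliminaries}\label{sect:def}

Let $R$ be a rose with vertex $o$ and finitely many oriented petals, which we identify with a basis of $F=\pi_1(R)$.

\begin{dfn} (\textbf{Graph over $R$}).
A \emph{graph over $R$} is a graph $Y$ with a map to $R$ taking vertices to $o$ and edges to petals. We write $Y_o$ for its set of vertices and $Y_e$ for its set of edges over the petal $e$. The orientation of $e$ gives initial and terminal vertex maps $\iota,\tau:Y_e\to Y_o$. A nontrivial cyclically reduced word determines a circle over $R$.
\end{dfn}

\begin{dfn} (\textbf{Stacking}).
Let $C$ be a finite disjoint union of circles over $R$. A \emph{stacking} of $C$ consists of total orders on $C_o$ and on each $C_e$ for which all the maps $\iota,\tau:C_e\to C_o$ are strictly increasing.
\end{dfn}

\begin{thm}[Louder--Wilton \cite{LW1}]\label{stack}
The circle of an indivisible cyclically reduced word admits a stacking.
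\end{thm}

In \cite{LW1} a stacking is an embedding $C\to R\times\mathbb{R}$ over $R$, and our orders are given by the second coordinate. The reverse of a stacking is a stacking. Stackings of several circles combine to a stacking of their disjoint union by placing the circles one above another.

\begin{dfn} (\textbf{Picture/inner/outer/value}).
Let $Q$ be a rose or a closed surface, $u$ a loop in $Q$, and $Z$ a compact, connected, oriented surface. A \emph{picture} on $Z$ over $(Q,u^n)$ consists of:
\begin{itemize}
\item A family of $D\geq0$ disjoint closed disks in the interior of $Z$. We write $\Sigma$ for the complement of their interiors.
\item A map $f:\Sigma\to Q$ taking the boundary of each disk to a loop freely homotopic to $u^{\pm n}$.
\end{itemize}
The boundaries of the disks are the \emph{inner} components of $\partial\Sigma$, and the components of $\partial Z$ are \emph{outer}. A path in $Z$ with endpoints in $\Sigma$ can be pushed into $\Sigma$. Its image under $f$ is then well defined modulo $\nc{u^n}$, and is called the \emph{value} of the path.
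\end{dfn}

\begin{lem}\label{cancel}
Suppose that a simple closed curve $\gamma\subset\Sigma$ bounds a disk $Z_0\subset Z$ containing exactly two of the $D$ disks, and that $f(\gamma)$ is null-homotopic in $Q$. Then there is a picture with $D-2$ disks which agrees with the given one outside $Z_0$ and assigns the same values to all paths with endpoints outside $Z_0$.
\end{lem}

\begin{proof}
Redefine $f$ on $Z_0$ using a null-homotopy of $f(\gamma)$. Any path with endpoints outside $Z_0$ can be pushed off $Z_0$.
\end{proof}

\begin{dfn} (\textbf{Normal form/paired/position/reduced}).
Suppose that $Q=R$ and that $u$ is indivisible and cyclically reduced, with circle $C$. A picture is in \emph{normal form} if each outer component spells a nontrivial cyclically reduced word, each inner component maps to $R$ through an $n$-fold covering of $C$, and $f$ is transverse to the midpoints of the petals.

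The preimage of these midpoints then consists of circles and \emph{arcs}, and each edge of $\partial\Sigma$ contains exactly one endpoint of an arc. The two edges at the ends of an arc are \emph{paired}. The \emph{position} of an inner edge or vertex is its image in $C$. The picture is \emph{reduced} if no two paired inner edges have the same position.
\end{dfn}

A picture whose outer components map to essential loops can be homotoped into normal form. Paired edges lie over the same petal. Since $\Sigma$ is oriented, the boundary orientation traverses them in opposite directions along that petal.

\begin{lem}\label{dipole}
If a picture in normal form is not reduced, then there is a curve $\gamma$ as in Lemma \ref{cancel}.
\end{lem}

\begin{proof}
Consider an arc pairing two inner edges with the same position. These edges are traversed in opposite directions, so they lie on distinct inner components, which run around $C$ in opposite directions. Let $Z_0$ be a regular neighborhood of the union of the arc and the two disks, and let $\gamma=\partial Z_0$. The arc maps to a point. Hence $f(\gamma)$ is freely homotopic to $u_1^nu_1^{-n}$, where $u_1$ is the loop $C$ based at the midpoint of the common position.
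\end{proof}

\section{Conjugacies lift}\label{sect:conj}

In this section $u\in F$ is indivisible and cyclically reduced, $n\geq2$, and $H=F/\nc{u^n}$. Let $A$ and $B$ be subgroups of $F$ generated by subsets of the basis. Suppose that $u$ involves a basis element $e_A\notin A$ and a basis element $e_B\notin B$. Thus $A$ and $B$ are \emph{Magnus subgroups}, and they embed in $H$ by the Freiheitssatz \cite{MKS}.

The following extends Newman's theorem that Magnus subgroups of $H$ are malnormal \cite{New}. We prove it in the form that we need.

\begin{prop}\label{conj}
Let $y$ and $z$ be nontrivial elements of $A\cup B$. Suppose that $hyh^{-1}=z$ in $H$ for some $h\in H$. Then $h$ has a preimage $\tilde h\in F$ such that $\tilde hy\tilde h^{-1}=z$ in $F$.
\end{prop}

\begin{proof}
After conjugating each of $y$ and $z$ within $A$ or $B$, we may assume that they are cyclically reduced. If $h_0\in F$ is any preimage of $h$, then $h_0yh_0^{-1}z^{-1}$ is a product of conjugates of $u^{\pm n}$. This gives a picture on an annulus whose outer components spell $z$ and $y$, and in which a path between their base-points has value $h$. Choose such a picture with $D$ minimal, and put it in normal form keeping the outer boundary fixed. It is reduced by Lemmas \ref{cancel} and \ref{dipole}. It suffices to show that $D=0$.

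Let $C_y$ and $C_z$ be the circles of the indivisible roots of $y$ and $z$. Stack $C$, $C_y$, and $C_z$ by Theorem \ref{stack}. Place each of $C_y$ and $C_z$ above $C$ if its word lies in $A$, and below $C$ otherwise. Every edge and vertex of $\partial\Sigma$ now has a position in the stacked union $C\sqcup C_y\sqcup C_z$.

Paired edges have different positions. For two inner edges this is reducedness. Two paired edges of the same outer component are traversed in opposite directions, so they cannot have the same position. In all other cases the positions lie on different circles. Call the higher edge of each pair \emph{upper} and the other \emph{lower}. If there are $N$ arcs, then there are $N$ upper edges.

Let $c^+$ be the highest edge of $C$ over $e_A$. An outer component which involves $e_A$ does not spell a word in $A$, so it was placed below $C$. Hence every inner edge in position $c^+$ is upper. Similarly, let $c^-$ be the lowest edge of $C$ over $e_B$. An outer component which involves $e_B$ spells a word in $A$, so it was placed above $C$. Hence every inner edge in position $c^-$ is lower.

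Each inner component passes alternately through $c^+$ and $c^-$, $n$ times each. It therefore contains at least $n$ maximal intervals of upper edges. Call a vertex of $\partial\Sigma$ a \emph{peak} if the edges on both sides of it are upper. A maximal interval of $r$ upper edges contains $r-1$ peaks, and a boundary component consisting of $r$ upper edges contains $r$ peaks. So there are at most $N-nD$ peaks.

Now cut $\Sigma$ along the arcs, and let $V$ be the number of boundary circles of the resulting surface. Each component of this surface has nonempty boundary, and so
\[V\geq\chi(\Sigma)+N=N-D.\]
Each of the $V$ circles alternates between sides of arcs and segments of $\partial\Sigma$, and each such segment contains one vertex. Two consecutive vertices on the circle are either both initial or both terminal vertices of a pair of paired edges. By the definition of a stacking, their positions are ordered in the same way as the positions of those edges. It follows that a vertex of highest position on the circle is a peak.

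Distinct circles give distinct peaks, so $N-D\leq V\leq N-nD$. Since $n\geq2$, we conclude that $D=0$.
\end{proof}

\section{The quotient is virtually special}\label{sect:special}

In this section let $g$ be the genus of $S$, let $\Gamma=\pi_1(S)$, and let $G=G(S,w,n)$ with $n\geq2$.

\subsection{A splitting}

\begin{lem}
There is a nonseparating simple closed curve $x$ on $S$ whose algebraic intersection number with $w$ is zero, but whose geometric intersection number with $w$ is not.
\end{lem}

\begin{proof}
Some primitive class in $H^1(S;\ZZ)$ vanishes on $w$, and it is dual to a nonseparating simple closed curve $x'$. Let $\psi$ be a pseudo-Anosov mapping class acting trivially on homology; these exist in every genus at least two \cite{FM}. The curves $\psi^j(x')$ are homologous to $x'$ and converge projectively to a filling lamination. The closed geodesic representing $w$ crosses this lamination, so it crosses the geodesic representing $\psi^j(x')$ for large $j$.
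\end{proof}

Cutting along $x$ gives a presentation
\[\Gamma=\langle x,t,a_2,b_2,\ldots,a_g,b_g\mid txt^{-1}=x[a_2,b_2]\cdots[a_g,b_g]\rangle.\]
Let $K$ be the kernel of the map $\Gamma\to\ZZ$ which takes $t$ to $1$ and the other generators to $0$. Then $w\in K$. The corresponding cover of $S$ is a bi-infinite chain of copies $S_l$, $l\in\ZZ$, of the surface obtained by cutting $S$ along $x$.

Put $x_l=t^lxt^{-l}$, and define $a_{r,l}$ and $b_{r,l}$ in the same way. For $i\leq j$ let $K_{[i,j]}=\pi_1(S_i\cup\cdots\cup S_j)$. This group is freely generated by the $a_{r,l}$ and $b_{r,l}$ with $i\leq l\leq j$, together with any one of $x_i,\ldots,x_{j+1}$. The group $K$ is the union of these subgroups, and conjugation by $t$ shifts the indices by one.

Let $s$ be minimal such that $w$ is conjugate in $\Gamma$ into $K_{[0,s]}$. Since $w$ cannot be homotoped off $x$, we have $s\geq1$. Set
\[F=K_{[0,s]},\qquad A=K_{[0,s-1]},\qquad B=K_{[1,s]}.\]
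Give $F$ the basis consisting of $x_1$ and the $a_{r,l}$ and $b_{r,l}$ with $0\leq l\leq s$. Both $A$ and $B$ are generated by subsets of this basis. Conjugation by $t$ is an isomorphism $\sigma:A\to B$, and Tietze transformations give
\[\Gamma=\langle F,t\mid tyt^{-1}=\sigma(y)\text{ for }y\in A\rangle.\]

Let $u\in F$ be a cyclically reduced conjugate of $w$. It is indivisible, and by minimality of $s$ it lies in neither $A$ nor $B$. We are thus in the setting of Section \ref{sect:conj}. In particular, $A$ and $B$ embed in $H=F/\nc{u^n}$, and $G$ is the HNN extension
\begin{equation}\label{hnn}
G=\langle H,t\mid tyt^{-1}=\sigma(y)\text{ for }y\in A\rangle.
\end{equation}

\subsection{The splitting is acylindrical}

\begin{lem}\label{acyl}
In the Bass--Serre tree of \eqref{hnn}, every segment with $s+2$ edges has trivial pointwise stabilizer.
\end{lem}

\begin{proof}
The edges of the tree are the cosets $qA$ with $q\in G$, and we orient $qA$ from the vertex $qH$ to the vertex $qt^{-1}H$. Suppose that a nontrivial $\gamma\in G$ fixes a segment with edges $q_1A,\ldots,q_LA$, where $L=s+2$. Then each $y_i=q_i^{-1}\gamma q_i$ is a nontrivial element of $A$.

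Suppose that two consecutive edges have the same initial vertex. Then some $h\in H\setminus A$ conjugates a nontrivial element of $A$ into $A$. By Proposition \ref{conj}, a preimage of $h$ does the same in $F$. This is impossible, since the free factor $A$ is malnormal in $F$. The same argument with $B$ in place of $A$ shows that consecutive edges cannot have the same terminal vertex.

The segment is therefore coherently oriented. Reversing it if necessary, we have $q_{i+1}=q_it^{-1}h_i^{-1}$ for some $h_i\in H$. Hence $y_{i+1}=h_i\sigma(y_i)h_i^{-1}$ in $H$. By Proposition \ref{conj}, $y_{i+1}$ is conjugate to $\sigma(y_i)$ in $F$.

Now regard the $y_i$ as elements of $\Gamma$. We have shown that $y_{i+1}$ is conjugate in $K$ to $ty_it^{-1}$. By induction, $y_L\in K_{[0,s-1]}$ is conjugate in $K$ to $t^{s+1}y_1t^{-s-1}\in K_{[s+1,2s]}$. Choose a hyperbolic metric on $S$ for which $x$ is a geodesic. The closed geodesic representing $y_L$ in the cyclic cover must then lie in both $S_0\cup\cdots\cup S_{s-1}$ and $S_{s+1}\cup\cdots\cup S_{2s}$. These subsurfaces are disjoint, a contradiction.
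\end{proof}

\begin{proof}[Proof of Theorem \ref{special}]
We use the following known results.
\begin{itemize}
\item[(i)] A finitely generated one-relator group with torsion is hyperbolic \cite{New} and virtually compact special \cite{Wise}.
\item[(ii)] Magnus subgroups of a hyperbolic one-relator group are quasiconvex \cite{Lin}.
\item[(iii)] Suppose that a finite graph of hyperbolic groups has edge groups which are quasiconvex in the adjacent vertex groups, and that all sufficiently long segments of its Bass--Serre tree have trivial pointwise stabilizer. Then its fundamental group is hyperbolic and the vertex groups are quasiconvex in it \cite{BF,Kap}.
\item[(iv)] A hyperbolic group which splits as an HNN extension over a quasiconvex subgroup, with virtually compact special hyperbolic vertex group, is virtually compact special. This is a case of Wise's quasiconvex hierarchy theorem \cite{Wise}; see also \cite{AGM}.
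\end{itemize}
By (i) and (ii), $H$ is hyperbolic and $A$ and $B$ are quasiconvex in $H$. By Lemma \ref{acyl} and (iii), $G$ is hyperbolic and $H$ is quasiconvex in $G$. Thus $A$ is quasiconvex in $G$, and (i) and (iv) complete the proof.
\end{proof}

\section{Pictures have few disks}\label{sect:count}

In this section $u$ is again an indivisible cyclically reduced word in $\pi_1(R)$, with circle $C$. The pushout and the filtration used below come from \cite{LW2}. The additional point is to control the loss caused by the outer boundary.

\begin{prop}\label{count} (cf.\ \cite{LW2}).
Let $Z$ have genus $g$ and $k\geq0$ boundary components. Consider a reduced picture in normal form on $Z$ over $(R,u^n)$, with $D\geq1$ disks. Suppose that:
\begin{itemize}
\item[(i)] Each outer component has at most two edges over each petal.
\item[(ii)] For some prime $p$, the map $f_*:H_1(\Sigma;\FF_p)\to H_1(R;\FF_p)$ has rank at least $2g$.
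\end{itemize}
Then $(n-1)D\leq 2k$.
\end{prop}

\begin{proof}
We define an integer $\delta$ and bound it from both sides. Write $b_1$ for the first Betti number and put $d=nD$.

\textbf{Step 1: The upper bound.} Let $Y$ be the graph dual to the preimage of the midpoints of the petals. It has one edge for each arc or circle of this preimage and one vertex for each complementary region, and it is a connected graph over $R$. Up to homotopy, $f$ factors through a map $\Sigma\to Y$ which is surjective on fundamental groups. Hence
\[b_1(Y)\leq b_1(\Sigma)=2g+D+k-1.\]

Let $P$ be the union of the inner components of $\partial\Sigma$. There are maps $P\to Y$ and $P\to C$ of graphs over $R$, and the second is a covering of degree $d$. For $x$ equal to $o$ or to a petal, let $W_x$ be the bipartite graph with vertex set $Y_x\sqcup C_x$ and edge set $P_x$, in which each element of $P_x$ joins its images in $Y_x$ and $C_x$. The maps $\iota$ and $\tau$ induce maps of graphs $W_e\to W_o$.

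Let $W$ be the pushout of $Y\leftarrow P\to C$. This is a connected graph over $R$. Its vertices are the components of $W_o$, and its edges over $e$ are the components of $W_e$. Now $W_x$ has $|Y_x|+|C_x|-|P_x|+b_1(W_x)$ components, and $\chi(C)=\chi(P)=0$. Therefore $\chi(W)=\chi(Y)+\delta$, where
\[\delta=b_1(W_o)-\sum_eb_1(W_e).\]
The map $Y\to R$ factors through $W$, so $b_1(W)\geq2g$ by (ii). Thus
\begin{equation}\label{upper}
\delta=b_1(Y)-b_1(W)\leq D+k-1.
\end{equation}

\textbf{Step 2: A filtration.} Fix a stacking of $C$. For $c\in C_x$, let $W_x^{<c}$ be the subgraph of $W_x$ spanned by $Y_x$ and the elements of $C_x$ below $c$. There are $d$ edges of $W_x$ at $c$. Let $\kappa(c)$ be the number of components of $W_x^{<c}$ which they meet. Adjoining $c$ and these edges increases the first Betti number by
\[\beta(c)=d-\kappa(c).\]
Consequently $b_1(W_x)=\sum_{c\in C_x}\beta(c)$. So $\delta$ is the sum of $\beta$ over the vertices of $C$ minus its sum over the edges of $C$.

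Let $c\in C_e$ and $c'=\iota(c)$. Since $\iota$ is strictly increasing, it maps $W_e^{<c}$ into $W_o^{<c'}$. Since $P\to C$ is a covering, it maps the $d$ edges at $c$ bijectively to the $d$ edges at $c'$. Hence $\kappa(c')\leq\kappa(c)$, that is, $\beta(c)\leq\beta(c')$. The same holds for $c'=\tau(c)$.

Now travel once around $C$, passing alternately through edges and vertices. The function $\beta$ does not decrease on passing from an edge to a vertex, and it does not increase on passing from a vertex to an edge. The total of its increases is $\delta$.

Moreover, $\beta$ vanishes somewhere. Indeed, if $c$ is the lowest element of a nonempty set $C_e$, then $W_e^{<c}$ has no edges. The $d$ edges at $c$ end at distinct elements of $Y_e$ because the picture is reduced, so $\kappa(c)=d$. It follows that
\begin{equation}\label{middle}
\delta\geq d-\kappa(c)\quad\text{for every edge $c$ of $C$.}
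\end{equation}
The number $\delta$ does not depend on the stacking, so \eqref{middle} also holds when $\kappa$ is computed using the reversed stacking.

\textbf{Step 3: The lower bound.} Fix a petal $e$ which occurs in $u$. For $c\in C_e$, let $\xi(c)$ be the number of inner edges in position $c$ which are paired with outer edges. By (i),
\[\sum_{c\in C_e}\xi(c)\leq 2k.\]
Let $\Theta$ be the graph with vertex set $C_e$ in which two positions are adjacent if some arc pairs inner edges in those positions. It has no loops, since the picture is reduced. If $\Theta$ has no edges, then $\xi(c)=d$ for each $c$. In this case $nD\leq2k$, and we are done.

Otherwise, choose a component of $\Theta$ containing an edge, and consider its blocks (its maximal connected subgraphs without a cut vertex). Call a vertex $c$ of this component \emph{good} if it is not a cut vertex and is the highest or lowest vertex of the unique block containing it.

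There are at least two good vertices. If the component is a single block, take its highest and lowest vertices. If not, it has at least two blocks which contain only one cut vertex each. In each of these blocks, the highest or the lowest vertex is not that cut vertex. It follows that some good vertex $c$ has $\xi(c)\leq k$.

Let $\Theta_c$ be the block containing $c$. Reversing the stacking if necessary, we may assume that $c$ is its highest vertex. The graph $\Theta_c\setminus\{c\}$ is connected, lies below $c$, and contains every neighbor of $c$. Hence all arcs which pair an edge in position $c$ with another inner edge lie in a single component of $W_e^{<c}$. There are $\xi(c)$ other arcs at position $c$, so $\kappa(c)\leq1+\xi(c)\leq 1+k$. By \eqref{middle} and \eqref{upper},
\[nD-1-k\leq\delta\leq D+k-1,\]
which is the required inequality.
\end{proof}

\section{Isomorphisms lift}\label{sect:lift}

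\subsection{A point with few preimages}

Suppose that $S$ and $S'$ both have genus $g\geq2$. Give $S'$ a hyperbolic metric, and represent $v$ by its closed geodesic.

\begin{lem}\label{area}
Consider a picture on $S$ over $(S',v^n)$ with $D\geq1$ disks. After a homotopy of $f$, each inner component runs along $v^{\pm n}$, and there is a closed disk $\Delta\subset S'\setminus v$ with the following property. The preimage $f^{-1}(\Delta)$ consists of $k$ disjoint disks, each mapped homeomorphically onto $\Delta$, where
\[k\leq 1+\frac{3D}{4g-4}.\]
\end{lem}

\begin{proof}
First homotope $f$ so that each inner component runs along $v^{\pm n}$. Decompose $\Sigma$ into triangles, with one vertex on each boundary component and no other vertices. The number of triangles is
\[T=D-2\chi(\Sigma)=4g-4+3D.\]
Straighten $f$ relative to the vertices. Each triangle then lifts to a map into the hyperbolic plane which either has image in a geodesic or is a homeomorphism onto a geodesic triangle. The boundary edges still run along $v^{\pm n}$.

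A geodesic triangle has area less than $\pi$, and $S'$ has area $\pi(4g-4)$. So the average number of preimages of a point of $S'$ is at most $T/(4g-4)$. The images of the edges and of the degenerate triangles form a closed set of measure zero which contains $v$. Choose a point outside this set with at most $T/(4g-4)$ preimages. The map $f$ is a local homeomorphism at each of them, so a small disk $\Delta$ about the point has the required property.
\end{proof}

\subsection{Proofs of the theorems}

\begin{proof}[Proof of Theorem \ref{lift}]
Write $\Gamma=\pi_1(S)$, $\Gamma'=\pi_1(S')$, and $G'=G(S',v,n)$. Since $p$ divides $n$, we have $H_1(G';\FF_p)=H_1(S';\FF_p)=\FF_p^{2g}$.

Choose preimages in $\Gamma'$ of the images under $\rho$ of a standard generating set of $\Gamma$. The surface relator, evaluated on these elements, is a product of conjugates of $v^{\pm n}$. Hence there is a picture on $S$ over $(S',v^n)$ in which the values of loops give $\rho$, up to conjugation. Choose one with $D$ minimal. We claim that $D=0$.

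Suppose that $D\geq1$, and apply Lemma \ref{area}. Let $Z$ and $\Sigma^\circ$ be obtained from $S$ and $\Sigma$ by removing the interiors of the $k$ disks in $f^{-1}(\Delta)$. The complement of the interior of $\Delta$ in $S'$ deformation retracts to a rose $R$ with $2g$ petals. Under this retraction $\partial\Delta$ spells the standard surface relator, which passes over each petal twice. The geodesic $v$ avoids $\Delta$, so it determines a cyclically reduced word $u$ in $\pi_1(R)$. This word is indivisible because $v$ is indivisible in $\Gamma'$.

We obtain a picture $\Sigma^\circ\to R$ on $Z$ over $(R,u^n)$, which we put in normal form. It is reduced. Otherwise Lemma \ref{dipole} would give a curve around two of the $D$ disks which is null-homotopic in $R$, and hence in $S'$. Applying Lemma \ref{cancel} to the original picture on $S$ would then contradict the minimality of $D$.

Condition (i) of Proposition \ref{count} holds by the choice of $R$. Condition (ii) holds because $\pi_1(\Sigma^\circ)\to\Gamma$ is surjective, $H_1(R;\FF_p)=H_1(G';\FF_p)$, and $\rho$ is surjective on homology. Therefore
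\begin{equation}\label{final}
(n-1)D\leq2k\leq 2+\frac{3D}{2g-2}.
\end{equation}
Since $n\geq4$ and $g\geq2$, this gives $3D\leq2+\frac32D$, so $D=1$. But then Lemma \ref{area} gives $k\leq\frac74$, so $k\leq1$, and the first inequality in \eqref{final} gives $3\leq2$. This proves the claim.

Thus $\rho$ lifts to a homomorphism $\theta:\Gamma\to\Gamma'$. The image of $\theta$ is generated by $2g$ elements and surjects onto $\FF_p^{2g}$, so it has rank exactly $2g$. If it had infinite index, it would be free of rank $2g$. Since finitely generated free groups are Hopfian, the $2g$-generator group $\Gamma$ would then be free, which is false. A subgroup of index $j$ in $\Gamma'$ has rank $2j(g-1)+2$, so the image has index one. Finally, $\theta$ is injective because surface groups are Hopfian.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rigid}]
Let $\alpha:G(S,w,m)\to G(S',v,n)$ be an isomorphism, and let $g$ and $g'$ be the genera of $S$ and $S'$. For a prime $p$ dividing $n$, the target surjects onto $\FF_p^{2g'}$, while the source is generated by $2g$ elements. So $g'\leq g$. Using a prime dividing $m$ gives $g\leq g'$.

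Apply Theorem \ref{lift} to the composition of $\alpha$ with the quotient map from $\pi_1(S)$. We obtain an isomorphism $\theta:\pi_1(S)\to\pi_1(S')$ which induces $\alpha$. Since $\alpha$ is injective, $\theta(w)^m$ and $v^n$ have the same normal closure.

By a theorem of Bogopolski \cite{Bog} and Howie \cite{How}, if two elements of a closed orientable surface group have the same normal closure, then one is conjugate to the other or to its inverse. So $\theta(w)^m$ is conjugate to $v^{\pm n}$. Centralizers of nontrivial elements of $\pi_1(S')$ are infinite cyclic, and $\theta(w)$ and $v$ are indivisible. Hence $m=n$ and $\theta(w)$ is conjugate to $v^{\pm1}$. By the Dehn--Nielsen--Baer theorem \cite{FM}, $\theta$ is induced by a homeomorphism, up to conjugation.
\end{proof}

\begin{proof}[Proof of Corollary \ref{out}]
Surjectivity is a special case of Theorem \ref{rigid}. An element of the kernel acts trivially on $H_1(G(S,w,n);\ZZ/n)=H_1(S;\ZZ/n)$. Since $n\geq3$, it preserves orientation and is either trivial or of infinite order, by Serre's lemma \cite{FM}. The stabilizer of a filling curve is finite, so in that case the kernel is trivial.
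\end{proof}

\subsection{Small exponents}

\begin{rmk}\label{two}
Let $\pi_1(S)=\langle a,b,c,d\mid[a,b]=[c,d]\rangle$ and $w=[a,b]$. In $G(S,w,2)$ we have $[d,c]=w^{-1}=w$. So fixing $a$ and $b$ and exchanging $c$ and $d$ defines an automorphism of $G(S,w,2)$. On $H_1(G(S,w,2);\ZZ)=H_1(S;\ZZ)$, it preserves the intersection number of $a$ and $b$ and reverses that of $c$ and $d$. No homeomorphism of $S$ does this, so Theorems \ref{rigid} and \ref{lift} fail for exponent $2$.
\end{rmk}

\begin{rmk}\label{three}
The hypothesis $n\geq4$ was used in the proofs of Theorems \ref{rigid} and \ref{lift} only to derive a contradiction from \eqref{final}. Suppose instead that $n=3$, $g\geq3$, and $v$ is nonzero in $H_1(S';\ZZ)$. The inner components of $\partial\Sigma$ sum to zero in homology, so equally many of them map to $v^3$ and to $v^{-3}$, and $D$ is even. On the other hand, \eqref{final} gives $2D\leq2+\frac34D$, so $D<2$. Thus both theorems hold in this case as well.
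\end{rmk}

\end{document}
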